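\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Nonlinear Milne problem for the Boltzmann equation]{The nonlinear Milne problem for the Boltzmann equation: Maxwell molecules with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Milne problem for the nonlinear Boltzmann equation of Maxwell molecules at an impermeable wall. The incoming distribution has finite moments and entropy and is otherwise arbitrary. No smallness or symmetry is required, and the collision operator is not truncated, not even by an angular cutoff. The solution converges at infinity to a single Maxwellian of positive density and temperature, which is determined by the moments at the wall. Since the mass flux vanishes, the conservation laws give no control of the temperature. We obtain this control from additional first integrals and from a Povzner inequality with a logarithmic angular weight, applied at all velocity scales at once. The estimates are uniform in the Knudsen number. They also yield the compressible Navier--Stokes--Fourier limit in a slab with Knudsen layers of any amplitude, at the optimal rate, with boundary values given by the Milne problem.
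\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the half-space problem
\begin{align}
 &v_1\partial_xF=Q(F,F),\qquad x>0,\quad v=(v_1,v_\perp)\in\R\times\R^2,\label{eq:m1}\\
 &F(0,v)=F_b(v)\quad\text{for }v_1>0,\qquad \av{v_1F}=0.\label{eq:m2}
\end{align}
Here $F\ge0$ is the distribution function of a gas, $F_b$ is given, and $\av{\cdot}$ denotes integration in $v$. The collision operator is that of Maxwell molecules,
\[
 Q(F,F)=\int_{\R^3}\int_{\mathbb S^2}b(\theta)\,(F'F'_*-FF_*)\,d\sigma\,dv_*,
 \qquad v',\,v'_*=\frac{v+v_*}2\pm\frac{|g|}2\sigma ,
\]
where $g=v-v_*$ and $\theta$ is the angle between $g$ and $\sigma$. The \emph{nonlinear Milne problem} asks for a solution which tends, as $x\to\infty$, to a Maxwellian
\[
 M_{\rho,u,T}(v)=\frac{\rho}{(2\pi T)^{3/2}}\exp\Big(-\frac{v_1^2+|v_\perp-u|^2}{2T}\Big),\qquad \rho,T>0,\quad u\in\R^2 .
\]

Problem \eqref{eq:m1}--\eqref{eq:m2} describes the Knudsen layer at a wall which no mass crosses. Its state at infinity supplies the boundary values for the fluid equations. For the analogous problem in radiative heat transfer, Ghattassi, Huo and Masmoudi \cite{GHM} proved existence and convergence to a constant for data of any size. They solve the problem on a bounded interval by monotonicity and then prove a weighted estimate independent of its length. They also suggest that their study could be useful for the Milne problems of other kinetic equations. We prove the counterpart of their existence theorem for the Boltzmann equation, which has no such monotonicity.

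The linear theory is classical: see \cite{BSS} for transport and \cite{BCN,CGS} for the linearized Boltzmann equation. Nonlinear half-space problems have been solved for data close to a Maxwellian \cite{GPS,UYY,LY,BG,HW}. See \cite{BGS} for a survey and \cite{CCD} for the time-dependent problem with zero Mach number at infinity. The Navier--Stokes limit in a slab with Maxwellian walls was obtained by a perturbative expansion in \cite{ELM}.

For large data, the closest work is that of Arkeryd and Nouri. They constructed $L^1$ solutions in a bounded slab for cutoff kernels \cite{AN95,AN00a}. In \cite{AN00b} they studied the Milne problem and a weak form of the hydrodynamic limit for a model whose collision operator is truncated both for large velocities and for small $|v_1|$. To our knowledge, no existence theorem for \eqref{eq:m1}--\eqref{eq:m2} with large data was known without such truncations.

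The two truncations remove the two main difficulties. The first is that all Maxwellians $M_{\rho,u,T}$ with the same pressure $\rho T$ carry the same fluxes of mass, momentum and energy. The conservation laws therefore allow $T$ and $u$ to drift without bound. The entropy inequality does not exclude a drift towards $T=\infty$ either, because a hot rarefied gas dissipates very little entropy. The second difficulty is that fluxes do not see particles with $v_1=0$. These could accumulate in dense sheets of large tangential velocity, and collisions between such sheets would produce fast particles.

Our argument has three parts. First, for Maxwell molecules the moments $\av{v_1^2v_\perp F}$ and $K=\av{v_1^2|v|^2F}$ satisfy exact equations. They play the role of the first integral $T+\av{\mu^2\psi}$ in \cite{GHM}, and they reduce the problem to a bound on $K$ at the wall. Conservation of energy bounds only a third moment there, so we have to exclude that $K$ is carried by a few very fast particles coming from far away. Second, we construct a weight which is decreased both by collisions with slow particles and by collisions between grazing particles. Third, a particle of speed $R$ has a free path of order $R$. We integrate the resulting inequality over a window of that size, for all $R$ simultaneously, and find that $\max K$ is bounded by a smaller power of itself.

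The second and third parts are the new ones. The use of the mass as space variable, the damped approximation and the control of concentrations by entropy dissipation follow \cite{AN95,AN00a}. The exact moment equations go back to Maxwell and to \cite{IT}; see \cite{GS} for their use in Fourier and Couette flows. Moment inequalities with radial weights are due to Povzner \cite{P}, and the linearization of the dissipation in terms of $\sqrt F$ is standard in hydrodynamic limits \cite{SR}.

\subsection{Main results}
As usual, $b$ is symmetrized so as to vanish for $\theta>\pi/2$. We assume:
\begin{itemize}
\item[\textbf{(A)}] $b\ge b_0>0$ on $(0,\pi/2]$. Either $b$ is integrable on $\mathbb S^2$, or it is integrable away from $\theta=0$ and $\theta^{2+\nu}b(\theta)$ has a finite positive limit as $\theta\to0$, for some $0<\nu<1$.
\end{itemize}
This covers cutoff kernels and the true inverse fifth power force, for which $\nu=\frac12$ \cite{V}. A function $F_b\ge0$ on $\{v_1>0\}$ or $\{v_1<0\}$, extended by zero, is called \emph{admissible} if
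\[
 0<\av{|v_1|F_b\,(1+|v|^k+\log_+F_b)}<\infty\qquad\text{for every }k\ge0 .
\]
A \emph{test function} is a $\phi\in C^2(\R^3)$ whose Hessian grows at most polynomially. We set
\[
 \A\phi(v,v_*)=\int_{\mathbb S^2}b\,(\phi'+\phi_*'-\phi-\phi_*)\,d\sigma .
\]

\begin{definition}\label{def}
A weak solution of \eqref{eq:m1} on a closed interval is a function $F\ge0$, together with nonnegative traces at the finite endpoints, with the following properties. For every $k$, the traces belong to $L^1(|v_1|(1+|v|^k)dv)$, and $\av{(1+|v|^k)F}$ and $\iint|g|^2(1+|v|^k)FF_*$ are locally integrable in $x$. For every test function, $\av{v_1\phi F}$ agrees almost everywhere and at the endpoints with a locally absolutely continuous function whose derivative is $\frac12\iint\A\phi\,FF_*$.
\end{definition}

Such solutions satisfy all the local conservation laws. Fluxes are always identified with their continuous representatives. To a distribution $F$ we associate
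\begin{equation}\label{eq:pUK}
 p=\av{v_1^2F},\qquad U=\frac{\av{v_1^2v_\perp F}}p,\qquad K=\av{v_1^2|v|^2F},\qquad
 \Theta=\frac15\Big(\frac Kp-|U|^2\Big).
\end{equation}
For $F=M_{\rho,u,T}$ one finds $(p,U,\Theta)=(\rho T,u,T)$.

\begin{theorem}[The nonlinear Milne problem]\label{thm1}
Assume \textbf{(A)} and let $F_b$ be admissible. Then \eqref{eq:m1}--\eqref{eq:m2} has a weak solution $F$ for which $p>0$, $U$ and $\Theta>0$ do not depend on $x$. With $M_\infty=M_{p/\Theta,U,\Theta}$, it satisfies
\begin{equation}\label{eq:conv1}
 \int_0^\infty\big\|\sqrt{F(x)}-\sqrt{M_\infty}\big\|_{L^2(\R^3)}^2\,dx<\infty .
\end{equation}
Moreover, for every $k$ and every test function $\phi$, as $x\to\infty$,
\begin{equation}\label{eq:conv2}
 \int_x^{x+1}\av{(1+|v|^k)|F-M_\infty|}\,dx'\to0,\qquad \av{v_1\phi F(x)}\to\av{v_1\phi M_\infty}.
\end{equation}
\end{theorem}

We call $(U,\Theta)$ an \emph{end state} of $F_b$. End states do not change when $F_b$ is multiplied by a constant $a>0$, because $aF(ax,v)$ is again a solution. For data on $\{v_1<0\}$ they are defined by reflection.

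The second theorem shows that end states are the boundary values of the hydrodynamic limit. Let $F_0$ on $\{v_1>0\}$ and $F_1$ on $\{v_1<0\}$ be admissible, with $\av{|v_1|F_0}=\av{|v_1|F_1}=1$. Consider a gas between two walls which re-emit all incident particles with these profiles:
\begin{equation}\label{eq:slab}
\begin{aligned}
 &v_1\partial_xF^\eps=\frac1\eps Q(F^\eps,F^\eps)\quad\text{on }[0,1],\qquad \int_0^1\av{F^\eps}\,dx=1,\\
 &F^\eps(0,v)=\av{(v_1)_-F^\eps(0)}\,F_0(v)\quad\text{for }v_1>0,\\
 &F^\eps(1,v)=\av{(v_1)_+F^\eps(1)}\,F_1(v)\quad\text{for }v_1<0 .
\end{aligned}
\end{equation}
The corresponding stationary Navier--Stokes--Fourier system is
\begin{equation}\label{eq:NSF}
 \partial_x(\rho T)=0,\quad \partial_x(T\partial_xu)=0,\quad
 \partial_x\Big(\frac{15}4T\partial_xT+Tu\cdot\partial_xu\Big)=0,\quad\int_0^1\rho\,dx=1 .
\end{equation}
In the variable $z=\int_0^x\rho$, its solution with boundary values $(u^0,T^0)$ and $(u^1,T^1)$ is
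\begin{equation}\label{eq:parab}
 \bar u=(1-z)u^0+zu^1,\qquad \bar T=(1-z)T^0+zT^1+\frac2{15}|u^1-u^0|^2z(1-z).
\end{equation}

\begin{theorem}[Hydrodynamic limit]\label{thm2}
Assume \textbf{(A)}. For all small $\eps>0$, problem \eqref{eq:slab} has a weak solution such that
\begin{equation}\label{eq:rate}
 \int_0^1\big\|\sqrt{F^\eps}-\sqrt{M^\eps}\big\|^2_{L^2(\R^3)}\,dx\le C\eps .
\end{equation}
Here $M^\eps$ is the local Maxwellian given by the solution of \eqref{eq:NSF} whose boundary values $(u^i_\eps,T^i_\eps)$ are the values of $(U,\Theta)$ for $F^\eps(i,\cdot)$, $i=0,1$. These stay in a compact subset of $\R^2\times(0,\infty)$, and every limit point of $(u_\eps^i,T_\eps^i)$ as $\eps\to0$ is an end state of $F_i$. If $F_0$ or $F_1$ is not the restriction of some $M_{\rho,u,T}$, then the left side of \eqref{eq:rate} is also at least $c\eps$.
\end{theorem}

We do not prove uniqueness, pointwise bounds on $F$, or a rate of decay beyond \eqref{eq:conv1}. The exact moment equations are special to Maxwell molecules, and the proof does not cover hard spheres.

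\subsection{Organization}
Section \ref{sec2} treats a bounded interval and contains the main estimate. Theorem \ref{thm1} is proved in Section \ref{sec3} and Theorem \ref{thm2} in Section \ref{sec4}. Appendix \ref{appA} contains two lemmas on the entropy dissipation, and Appendix \ref{appB} a compactness lemma. Unless stated otherwise, constants $c,C>0$ depend only on $b,F_0,F_1$ and the order of the moment under consideration.

\section{Existence on the bounded interval}\label{sec2}

Write $\rho=\av F$, $f=F/\rho$ and $u=\av{v_\perp f}$. In the mass variable $dy=\rho\,dx$ we consider
\begin{equation}\label{eq:B}
\begin{aligned}
 &v_1\partial_yF=\rho^{-1}Q(F,F),\qquad 0\le y\le B,\\
 &F(0,v)=F_0(v)\ \ (v_1>0),\qquad F(B,v)=jF_1(v)\ \ (v_1<0),
\end{aligned}
\end{equation}
where $j=\av{(v_1)_+F(B)}$. We use the notation
\begin{gather*}
 J=\av{v_1F},\qquad S=\av{v_1v_\perp F},\qquad E=\av{v_1|v|^2F},\qquad W=(|v|^2+|v_*|^2)^{1/2},\\
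 \Pi[\psi]=\frac1\rho\iint|g|^2\psi\,FF_*,\qquad
 D(F)=\frac1\rho\iiint(F'F_*'-FF_*)\log\frac{F'F'_*}{FF_*}\,\frac{d\sigma}{4\pi}\,dv\,dv_* ,
\end{gather*}
and $\HH(F)=F\log(F/M_0)-F+M_0\ge0$ with $M_0=e^{-|v|^2}$. A solution of \eqref{eq:B} is required to have $0<\rho<\infty$ almost everywhere, $\Pi[1+W^k]\in L^1(0,B)$ for all $k$, and
\begin{equation}\label{eq:weak}
 \frac{d}{dy}\av{v_1\phi F}=\frac1{2\rho}\iint\A\phi\,FF_*
\end{equation}
for all test functions, with traces as in Definition \ref{def}.

\begin{theorem}\label{thm3}
There is $B_0\ge1$ such that, for $B\ge B_0$, problem \eqref{eq:B} has a solution with $J=0$ and $p,S,E$ constant which satisfies, with constants independent of $B$,
\begin{gather}
 c\le p,\,j\le C,\qquad \int_0^BD(F)\,dy+\sum_{y=0,B}\av{|v_1|\HH(F(y))}\le C,\label{eq:e1}\\
 \sup_y\av{v_1^2(1+|v|^k)F}+\sup_{|I|\le1}\int_I\Pi[1+W^k]\,dy+\sum_{y=0,B}\av{|v_1||v|^kF(y)}\le C_k,\label{eq:e2}\\
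 \rho\ge c,\qquad |S|+|E|\le C/B,\label{eq:e3}\\
 \Theta\ge c,\qquad U(Bz)=\bar u(z),\qquad|\Theta(Bz)-\bar T(z)|\le CB^{-1/2}\quad(0\le z\le1).\label{eq:e4}
\end{gather}
Here $I$ ranges over subintervals of $[0,B]$, and $\bar u,\bar T$ are given by \eqref{eq:parab} with the values of $(U,\Theta)$ at $y=0$ and $y=B$.
\end{theorem}

Let $b_n$ equal $b$ for $\theta>1/n$ and $b_0$ for $\theta\le1/n$. We prove the theorem for these integrable kernels, with constants independent of $n$, and let $n\to\infty$ at the end.

\subsection{Moment identities}
The points $v,v',v_*,v_*'$ are the vertices of a rectangle contained in the ball of radius $W$. Its sides $\xi=v'-v$ and $\xi_*=v'_*-v$ satisfy $|\xi||\xi_*|=\frac12|g|^2\sin\theta$, and
\begin{equation}\label{eq:rect}
 \phi'+\phi'_*-\phi-\phi_*=-\int_0^1\!\!\int_0^1\nabla^2\phi(v+s\xi+t\xi_*)[\xi,\xi_*]\,ds\,dt .
\end{equation}
Since $\int b\,\theta\,d\sigma<\infty$, the function $\A\phi$ is continuous and
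\begin{equation}\label{eq:Abd}
 |\A\phi|\le |g|^2\sup_{|w|\le W}|\nabla^2\phi(w)|\int b\,\theta\,d\sigma .
\end{equation}
Let $\lambda=\frac14\int b\sin^2\theta\,d\sigma$. For the kernels $b_n$ this number lies between two positive constants. With $g'=|g|\sigma$, averaging over the azimuth gives
\[
 \int b\,(g_i'g_l'-g_ig_l)\,d\sigma=2\lambda(|g|^2\delta_{il}-3g_ig_l).
\]
Hence, with $V=(v+v_*)/2$,
\begin{equation}\label{eq:Apoly}
 \A(v_iv_l)=\lambda(|g|^2\delta_{il}-3g_ig_l),\qquad
 \A(v_1|v|^2)=2\lambda(|g|^2V_1-3g_1\,g\cdot V).
\end{equation}

Now suppose that $J=0$. Expanding the products, we get
\begin{equation}\label{eq:pair}
 \av{v_1\phi F}=\frac1{2\rho}\iint g_1(\phi-\phi_*)FF_*,\qquad
 \av{v_1^2\phi F}+p\av{\phi f}=\frac1\rho\iint g_1^2\phi\,FF_* .
\end{equation}
For a solution, $p,S,E$ are constant. Since $2g\cdot V=|v|^2-|v_*|^2$, formulas \eqref{eq:weak} and \eqref{eq:Apoly} give
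\begin{equation}\label{eq:exact}
 \av{v_1^3F}'=\lambda\big(\tfrac12\Pi[1]-3p\big),\qquad pU'=-3\lambda S,\qquad K'=-2\lambda(E+u\cdot S),
\end{equation}
where the prime on a moment denotes $d/dy$. Finally,
\begin{equation}\label{eq:Theta}
 \av{v_1^4F}\le5p\Theta=\min_{w_1=0}\av{v_1^2|v-w|^2F}\le K,\qquad
 p\,|u-U|\le(5p\Theta\,\Pi[1])^{1/2}.
\end{equation}
The last bound follows from $p(U-u)=\av{v_1^2(v_\perp-u)F}$ and the Cauchy--Schwarz inequality.

\subsection{A Povzner inequality with an angular weight}
A radial weight can increase in any collision between particles of comparable speeds. The weight below can increase only if, in addition, one of the two particles has a normal velocity at least of the order of $|g|$. Such collisions are controlled by fluxes.

\begin{lemma}\label{lem:pov}
Let $\varphi$ be positive and smooth on $(0,\infty)$, with $\varphi(r)/r^4$ nondecreasing and $r^i|\varphi^{(i)}(r)|\le C\varphi(r)$ for $i\le3$. Put $\psi(r)=\varphi(r)/r^2$. There are a smooth function $\zeta\ge1$ on $[-1,1]$ and constants $c,C,\eta>0$ such that $\phi(v)=\varphi(|v|)\zeta(v_1/|v|)$ satisfies, for all the kernels $b_n$,
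\begin{equation}\label{eq:pov}
 \A\phi\le-c|g|^2\psi(W)+C(v_1^2+v_{*1}^2)\,\psi(W)\,\mathbf 1_{\{|v|,|v_*|\ge\eta W\}} .
\end{equation}
\end{lemma}

\begin{proof}
We take
\[
 \zeta(t)=1+\frac\delta2\log\frac2{t^2+\gamma^2},\qquad 0<\delta,\gamma<1,
\]
and choose first $\delta$, then $\gamma$. Note that $\varphi(2r)\le C\varphi(r)$ and that $\phi\in C^3$, with $|\nabla^i\phi(w)|\le C_\gamma\varphi(W)/W^i$ for $|w|\le W$ and $i\le3$.

\emph{Step 1: A partner at rest.} Let $v_*=0$, $t=v_1/|v|\ne0$ and $\chi=\theta/2$. Then $|v'|=|v|\cos\chi$ and $|v'_*|=|v|\sin\chi$. If $\vartheta$ is the azimuth, the direction cosines of $v'$ and $v_*'$ are
\[
 t'=t\cos\chi+\sqrt{1-t^2}\sin\chi\cos\vartheta,\qquad
 t'_*=t\sin\chi-\sqrt{1-t^2}\cos\chi\cos\vartheta .
\]
As a function of $-\log|t|$, $\zeta$ is concave, with slope $\delta_t\in[0,\delta]$. Hence $\zeta(t')\le\zeta(t)-\delta_t\log|t'/t|$, and likewise for $t_*'$. We use the elementary integral
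\[
 \ell(z):=\frac1{2\pi}\int_0^{2\pi}\log|1+z\cos\vartheta|\,d\vartheta=
 \begin{cases}\log\frac{1+\sqrt{1-z^2}}2,&0\le z\le1,\\[2pt] \log\frac z2,&z\ge1.\end{cases}
\]
Since $\varphi/r^4$ is nondecreasing and $\cos^4\chi+\sin^4\chi=1-\frac12\sin^2\theta$, we obtain
\[
 \A\phi(v,0)\le\varphi(|v|)\big(-2\lambda\zeta(t)-\delta_t\mathcal I\big),
\]
where, with $s=\sqrt{1-t^2}/|t|$,
\[
 \mathcal I=\int b_n\Big(\cos^4\chi\,[\log\cos\chi+\ell(s\tan\chi)]+\sin^4\chi\,[\log\sin\chi+\ell(s\cot\chi)]\Big)d\sigma .
\]

We claim that $\mathcal I\ge-C$, uniformly in $n$ and $s$. Because $\ell\ge-\log2$, only the term with $\ell(s\tan\chi)$ needs an argument, and only for nonintegrable $b$ and small angles $\theta>1/n$. An integration by parts gives
\[
 \nu\int_0^\infty\frac{\ell(z)}{z^{1+\nu}}\,dz=\frac1\nu-\int_0^1\Big(\frac1{\sqrt{1-z^2}}-1\Big)\frac{dz}{z^{1+\nu}}>0 ,
\]
since the last integral increases with $\nu$ and equals $1$ at $\nu=1$. Choose $q>1$ close to $1$ and $N$ large, so that $\tilde\ell=q^{-1}\min(\ell_+,N)-q\ell_-$ also has a positive integral against $z^{-1-\nu}dz$. The function $\tilde\ell$ is negative on $(0,2)$ and positive on $(2,\infty)$. Therefore $\int_{z_0}^\infty\tilde\ell\,z^{-1-\nu}dz\ge0$ for every $z_0\ge0$. By \textbf{(A)}, in the variable $\tau=\tan\chi$ the measure $b\cos^4\chi\,d\sigma$ has a density between $q^{-1}\kappa\tau^{-1-\nu}$ and $q\kappa\tau^{-1-\nu}$ on some interval $(0,\tau_0)$, where $\kappa>0$. The contribution of any interval $(\tau_1,\tau_0)$ is thus at least
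\[
 \kappa\int_{\tau_1}^{\tau_0}\frac{\tilde\ell(s\tau)}{\tau^{1+\nu}}\,d\tau
 \ge-\kappa\int_{\tau_0}^\infty\frac{\tilde\ell(s\tau)}{\tau^{1+\nu}}\,d\tau\ge-\frac{\kappa N}{\nu\tau_0^\nu}.
\]
This proves the claim. We fix $\delta$ so small that $\A\phi(v,0)\le-c\varphi(|v|)$ for every $\gamma$. By continuity this also holds when $t=0$.

\emph{Step 2: Two grazing particles.} Let $v_1=v_{*1}=0$ and $r=|g|/W\in(0,\sqrt2]$. The function
\[
 Z(t)=1-\frac{\zeta(t)}{\zeta(0)}=\frac{\delta\log(1+t^2/\gamma^2)}{2+\delta\log(2/\gamma^2)}\in[0,1]
\]
is increasing and concave in $t^2$. It vanishes at $0$, and it tends to $1$ as $\gamma\to0$ if $t\ne0$. Both outgoing direction cosines have modulus at least $r|\sigma_1|/2$, where $\sigma_1=\sin\theta\cos\vartheta$. Put $Z_r=Z(r\sigma_1/2)$, $\Sigma=\varphi(|v|)+\varphi(|v_*|)$ and $\Sigma'=\varphi(|v'|)+\varphi(|v_*'|)$. Then
\[
 \frac{\phi'+\phi_*'-\phi-\phi_*}{\zeta(0)}\le(1-Z_r)(\Sigma'-\Sigma)-Z_r\Sigma .
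\]
We have $\Sigma\ge c\varphi(W)$ and, by \eqref{eq:rect}, $|\Sigma'-\Sigma|\le C\theta r^2\varphi(W)$. With constants $C_1,c_1$ independent of $\gamma$, it follows that
\[
 \frac{\A\phi}{\zeta(0)|g|^2\psi(W)}\le C_1\int b\,\theta\,(1-Z_r)\,d\sigma-c_1\frac{m(r)}{r^2},\qquad
 m(r)=\int_{\theta\le\pi/2}Z_r\,d\sigma .
\]
By concavity, $m(r)/r^2$ is nonincreasing. Fix $r_0\in(0,1)$ with $c_1r_0^{-2}\ge1+C_1\int b\,\theta\,d\sigma$. By dominated convergence we can fix $\gamma$ such that $m(r_0)\ge1$ and $C_1\int b\,\theta(1-Z_{r_0})\,d\sigma\le c_1/4$. The right side is then at most $-1$ for $r\le r_0$, and at most $-c_1/4$ for $r\ge r_0$.

\emph{Step 3: Nearby configurations.} Write $g=|g|Oe_1$ with a rotation $O$, and substitute $\sigma=O\sigma_0$ in \eqref{eq:rect}. If $V$ and $|g|$ are changed by at most $\eta W$, and $O$ by at most $\eta$, the bounds on $\nabla^2\phi$ and $\nabla^3\phi$ show that $\A\phi/|g|^2$ changes by at most $C\eta\psi(W)$. If $|v_*|\le\eta W$, we compare $(v,v_*)$ with $(v,0)$. The case $|v|\le\eta W$ is symmetric. If $|v_1|+|v_{*1}|\le\eta|g|$, we compare with the projections of $v$ and $v_*$ on $\{v_1=0\}$. For small $\eta$, Steps 1 and 2 give $\A\phi\le-c|g|^2\psi(W)$ in all these cases. In the remaining case $|v|,|v_*|\ge\eta W$ and $|g|^2\le2\eta^{-2}(v_1^2+v_{*1}^2)$, so \eqref{eq:pov} follows from \eqref{eq:Abd}.
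\end{proof}

Let $\phi^{(k)}$ be the weight obtained from $\varphi=r^k$, $k\ge4$. For every $F\ge0$ with finite moments, \eqref{eq:pov} gives
\begin{equation}\label{eq:povk}
 \frac1{2\rho}\iint\A\phi^{(k)}FF_*\le-c\,\Pi[W^{k-2}]+Cp\av{|v|^{k-2}f}.
\end{equation}

\subsection{Existence for integrable kernels}

\begin{proposition}\label{prop:ex}
For every $n$ and every $B\ge1$, problem \eqref{eq:B} with kernel $b_n$ has a solution with $J=0$ which satisfies \eqref{eq:e1}, with constants independent of $n$ and $B$.
\end{proposition}

\begin{proof}
\emph{Step 1: A damped problem.} Put $\beta=\int b_n\,d\sigma$ and write $\rho^{-1}Q(F,F)=\beta(G[F]-F)$. The function $G[F]\ge0$ has the same mass and energy as $F$, and $\av{\HH(G[F])}\le\av{\HH(F)}$. Indeed, a collision is a Markov kernel on pairs which preserves $M_0\otimes M_0$. It decreases the relative entropy of $f\otimes f$, the image has both marginals equal to $G[F]/\rho$, and relative entropy with respect to a product is superadditive.

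Fix $0<\alpha\le1/B$ and a large number $j_*$. Given $\tilde F$, let $F$ solve
\[
 v_1\partial_yF+(\beta+\alpha)F=\beta G[\tilde F]
\]
with incoming data $F_0$ and $\min(j,j_*)F_1$, where $j=\av{(v_1)_+F(B)}$. This is done by explicit integration, first for $v_1>0$ and then for $v_1<0$. Let $\mathcal C\subset L^1((0,B)\times\R^3)$ be defined by
\begin{gather*}
 F\ge\underline F:=F_0e^{-(\beta+1)B/|v_1|},\qquad \int_0^B\av{\HH(F)}\,dy\le A_1,\\
 \|\av{v_1^2F}\|_{L^\infty}+\|v_1\partial_yF\|_{\mathcal M}\le A_2,\qquad
 \int_0^B\av{\phi^{(k)}F}\,dy\le A_k\quad(k=4,5,\dots),
\end{gather*}
where $\|\cdot\|_{\mathcal M}$ is the total variation. This set is convex and closed, and it is weakly compact by the Dunford--Pettis theorem.

We choose the $A_i$ successively so that $\tilde F\mapsto F$ preserves $\mathcal C$. In this step constants may depend on $\alpha,n,B,j_*$. By convexity,
\[
 v_1\partial_y\HH(F)+(\beta+\alpha)\HH(F)\le\beta\HH(G[\tilde F])+\alpha M_0 .
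\]
Thus $(\beta+\alpha)\int\av{\HH(F)}\le C+\beta A_1$, and $A_1=C/\alpha$ will do. This bounds the total mass and energy. The equation and the explicit formula for $F$ then determine $A_2$. By \eqref{eq:povk}, the bound $\av{\tilde F}\ge\av{\underline F}>0$ and Young's inequality,
\[
 (\beta+\alpha)\int_0^B\av{\phi^{(k)}F}\,dy\le C+\Big(\beta+\frac\alpha2\Big)A_k ,
\]
with $C$ independent of $A_k$. This determines $A_k$. The solution with zero source obeys the same bounds, so $\mathcal C\neq\emptyset$.

Let $\tilde F_i\rightharpoonup\tilde F$ in $\mathcal C$. Averages of $\tilde F_i$ against bounded functions of $v$ supported away from $v_1=0$ are bounded in $BV(0,B)$. By equi-integrability, all averages against bounded functions converge strongly in $L^1(0,B)$. Along a subsequence, $\tilde F_i(y)\to\tilde F(y)$ narrowly for almost every $y$. Hence $G[\tilde F_i]\to G[\tilde F]$ in distributions, and weakly in $L^1$ by the entropy bound. The map is therefore weakly continuous on $\mathcal C$, whose weak topology is metrizable. The Schauder--Tychonoff theorem gives a solution $F\in\mathcal C$ of
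\begin{equation}\label{eq:damp}
 v_1\partial_yF+\alpha F=\rho^{-1}Q(F,F).
\end{equation}

\emph{Step 2: Bounds independent of $\alpha,n,B$.} Let $\hat\jmath=\min(j,j_*)$. We have $J'=-\alpha\rho$ and $J(B)\ge0$, so $J\ge0$ and $p'=-\alpha J\le0$. At $y=0$ the outgoing mass flux is at most $1$. The total outgoing energy flux is at most $C(1+\hat\jmath)$. By the Cauchy--Schwarz inequality,
\[
 \hat\jmath\,\av{v_1^2F_1}\le p(B)\le p(0)\le C+C(1+\hat\jmath)^{1/2}.
\]
So $\hat\jmath$ and $p$ are bounded independently of $j_*$. If $j_*$ was chosen large, then $\hat\jmath=j$.

Multiply \eqref{eq:damp} by $\log(\delta+F/M_0)$, integrate, and let $\delta\downarrow0$. The functions $F\log(F/M_0)$ and $G[F]\log_+(F/M_0)$ are integrable by the entropy bounds of Step 1. Monotone convergence then shows that $G[F]\log(F/M_0)$ is integrable, so the usual symmetrization is legitimate. Since $b_n\ge b_0$ and $\alpha B\le1$, it gives
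\begin{equation}\label{eq:ent}
 \sum_{y=0,B}\av{|v_1|\HH(F(y))}+\int_0^B\big(\alpha\av{\HH(F)}+cD(F)\big)\,dy\le C .
\end{equation}

\emph{Step 3: The limit $\alpha\to0$.} Here constants may depend on $n$ and $B$. Since $\int|v-v_*|^2\underline F_*\,dv_*\ge c(1+|v|^2)$, we have $\Pi[W^{k-2}]\ge c\av{|v|^kf}$. The last term of \eqref{eq:povk} can thus be absorbed, up to a constant, and
\[
 \sum_{y=0,B}\av{|v_1||v|^kF(y)}+\int_0^B\big(\alpha\av{|v|^kF}+\Pi[W^{k-2}]\big)\,dy\le C_k,\qquad k\ge4 .
\]
The test function $v_1^2$ and \eqref{eq:Apoly} bound $\int\Pi[1]\,dy$. The test functions $v_1|v|^{2k}$ and \eqref{eq:Abd} then bound $\sup_y\av{v_1^2|v|^{2k}F}$.

For large $N$ we have $F\le NM_0+\HH(F)/(\log N-1)$, so \eqref{eq:ent} gives $\alpha\int\rho\,dy\to0$. By interpolation, $\alpha\int\av{|v|^kF}\,dy\to0$ for every $k$. In particular $J\to0$ uniformly. The inequality $F\ge\underline F$ gives the lower bound in \eqref{eq:KL}. Lemma \ref{lem:comp} now provides a solution of \eqref{eq:B} with $J=0$ and the upper bounds in \eqref{eq:e1}, with the constants of Step 2. Finally, $\av{v_1^2F_0}\le p(0)=p(B)\le C(j+\sqrt j)$ gives the lower bounds.
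\end{proof}

\subsection{Weighted estimate}

\begin{proposition}\label{prop:main}
The solutions of Proposition \ref{prop:ex} satisfy \eqref{eq:e2} and \eqref{eq:e3}, with constants independent of $n$ and $B\ge1$.
\end{proposition}

\begin{proof}
By conservation of mass and energy,
\begin{equation}\label{eq:wall}
 \sum_{y=0,B}\av{|v_1|(1+|v|^2)F(y)}\le C,\qquad\text{and hence } |S|\le C .
\end{equation}
Let $R_0=\max(1,\max_yK)^{1/2}$, which is finite because $K$ is continuous. We have to bound $R_0$. Since $|\av{v_1^3F}|\le\sqrt{pK}$, the first identity in \eqref{eq:exact} gives
\begin{equation}\label{eq:Pi1}
 \int_I\Pi[1]\,dy\le C(|I|+R_0)\qquad\text{for every interval }I\subset[0,B].
\end{equation}

\emph{Step 1: One velocity scale.} Fix $a\ge6$ and apply Lemma \ref{lem:pov} to $\varphi(r)=r^{a+2}(1+r^2)^{1-a/2}$. Then $\psi(r)$ is comparable to $\min(r^a,r^2)$. For $R\ge R_0$ put
\[
 \phi_R(v)=R^2\phi(v/R),\qquad\psi_R(r)=\psi(r/R),\qquad\Phi_R=\av{v_1\phi_RF}.
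\]
Inequality \eqref{eq:pov} holds for $\phi_R$ and $\psi_R$ with the same constants. On the set $\{|v|,|v_*|\ge\eta W\}$ we have $v_1^2\psi_R(W)\le Cv_1^2|v|^2\,\psi_R(|v_*|)/|v_*|^2$. The function $\psi_R(r)/r^2$ is nondecreasing. By symmetry and the second identity in \eqref{eq:pair}, the last term of \eqref{eq:pov} therefore contributes to $\Phi_R'$ at most
\[
 CK\av{|v|^{-2}\psi_R(|v|)f}\le CR_0^2\,\Pi[W^{-2}\psi_R(W)].
\]
Where $W$ exceeds a large multiple of $R_0$, this is absorbed by the negative term. Elsewhere we use $\psi_R(W)\le(W/R)^a$. Together with the first identity in \eqref{eq:pair}, this gives
\begin{equation}\label{eq:diff}
 \Phi_R'\le-c\,\Pi[\psi_R(W)]+C(R_0/R)^a\,\Pi[1],\qquad|\Phi_R|\le C\,\Pi[W\psi_R(W)].
\end{equation}

\emph{Step 2: All scales together.} Fix $y_0\in[0,B]$ and $L\ge1$, and set
\begin{gather*}
 \omega_R(y)=e^{-|y-y_0|/(LR)},\qquad X(R)=\frac1R\int_0^B\omega_R\,\Pi[\psi_R(W)]\,dy,\\
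 Y(R)=\frac1R\sum_{y=0,B}\omega_R(y)\av{|v_1|\phi_RF(y)}.
\end{gather*}
The bound on $\Phi_R$ in \eqref{eq:diff} carries one more power of $W$ than the dissipation. We pass this power to the larger scales by means of
\[
 W\psi_R(W)\le CR\sum_{i\ge0}8^i\psi_{2^iR}(W),\qquad\omega_R\le\omega_{2^iR}.
\]
To check the first inequality, keep the term $i=0$ if $W\le R$, and otherwise the term with $2^iR\le W<2^{i+1}R$.

Multiply the differential inequality in \eqref{eq:diff} by $\omega_R/R$ and integrate by parts. The outgoing particles appear with a favorable sign. The incoming fluxes of $\phi_R$ are at most $CR^{-a}$. By \eqref{eq:Pi1}, $\int\omega_R\Pi[1]\,dy\le CLR$. Since $|\omega_R'|=\omega_R/(LR)$, we obtain
\[
 X(R)+Y(R)\le CL\Big(\frac{R_0}R\Big)^a+\frac CL\sum_{i\ge0}16^iX(2^iR),
\]
with $C$ independent of $L$. The number $N=\sup_{R\ge R_0}(R/R_0)^aX(R)$ is finite, because $\Pi[W^a]$ is integrable. As $2^a>16$, it satisfies $N\le CL+CN/L$. Fixing $L$ large, we conclude that
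\begin{equation}\label{eq:XY}
 X(R)+Y(R)\le C_a(R_0/R)^a\qquad\text{for all }R\ge R_0,\ y_0\in[0,B].
\end{equation}

\emph{Step 3: The bound on $R_0$.} Take $a=6$ and $y_0\in\{0,B\}$. For $|v|\le R$ we have $v_1^2|v|^2\le R|v_1||v|^2$. For $|v|\ge R$ we have $v_1^2|v|^2\le CR|v_1|\phi_R$. By \eqref{eq:wall} and \eqref{eq:XY}, $K(y_0)\le CR+CR_0^6R^{-4}$. The choice $R=R_0^{6/5}$ gives
\begin{equation}\label{eq:Kwall}
 K(0)+K(B)\le CR_0^{6/5}.
\end{equation}
Since $|U|^2\le K/p$, the second identity in \eqref{eq:exact} yields $|S|B\le CR_0^{3/5}$. Together with $|S|\le C$ this gives $|S|\sqrt B\le CR_0^{3/10}$. By \eqref{eq:Theta} and \eqref{eq:Pi1},
\[
 \int_0^B|u|\,dy\le CR_0\int_0^B\big(1+\Pi[1]^{1/2}\big)\,dy\le CR_0\big(B+\sqrt{BR_0}\big).
\]
By the third identity in \eqref{eq:exact}, $K$ differs from the affine interpolation of its end values by at most $C|S|\int|u|\,dy\le CR_0^{9/5}$. With \eqref{eq:Kwall} we arrive at
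\[
 R_0^2\le CR_0^{9/5},\qquad\text{so that}\qquad R_0\le C .
\]

\emph{Step 4: Conclusion.} We now have $\rho\ge p^2/K\ge c$ and $|S|\le C/B$. Integrating the equation for $K$ gives $|E|\le C/B$. Since $a$ and $y_0$ are arbitrary, \eqref{eq:XY} and \eqref{eq:Pi1} bound the last two terms in \eqref{eq:e2}. By \eqref{eq:pair} and \eqref{eq:Abd}, the function $\av{v_1^2|v|^{2k}F}$ and its derivative are then bounded in $L^1$ on unit intervals. This bounds the first term.
\end{proof}

\subsection{Lower bound on the temperature}

\begin{proof}[Proof of Theorem \ref{thm3}]
We first prove \eqref{eq:e4} for the kernels $b_n$. By \eqref{eq:exact}, $U$ is affine and
\[
 5p\Theta'=-2\lambda E+4\lambda U\cdot S-2\lambda(u-U)\cdot S .
\]
Without the last term this would give $\Theta''=-\frac4{15}|U'|^2$, which is the equation satisfied by $\bar T(y/B)$. Hence
\begin{equation}\label{eq:Tdiff}
 \sup_z|\Theta(Bz)-\bar T(z)|\le\frac CB\int_0^B|u-U|\,dy .
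\end{equation}
Let $\tau>0$. Where $\Theta\le\tau$, \eqref{eq:Theta} gives $|u-U|\le C(\tau\Pi[1])^{1/2}$. Where $\Theta>\tau$, Lemma \ref{lem:stab} and \eqref{eq:pair} give $|u-U|\le C_\tau(D(F)\,\Pi[1+W^2])^{1/2}$. By \eqref{eq:e1} and \eqref{eq:e2}, the right side of \eqref{eq:Tdiff} is at most $C\sqrt\tau+C_\tau B^{-1/2}$.

At the walls, $5p\Theta\ge\min(\av{v_1^4F_0},j\av{v_1^4F_1})\ge c$. Since $\bar T$ is concave, $\bar T\ge c$ on $[0,1]$. Choosing $\tau$ small and then $B_0$ large, we get $\Theta\ge c$ for $B\ge B_0$. Repeating the estimate with $\tau$ below this bound proves \eqref{eq:e4}.

Now fix $B\ge B_0$ and let $n\to\infty$. By \eqref{eq:Theta} and \eqref{eq:e1}--\eqref{eq:e4}, Lemma \ref{lem:comp} applies. It gives a solution for the kernel $b$ with the same bounds.
\end{proof}

\section{Existence and convergence for the nonlinear Milne problem}\label{sec3}

\subsection{Existence}
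\begin{proof}[Proof of Theorem \ref{thm1}, existence]
By scaling we may assume that $\av{v_1F_b}=1$. Take $F_0=F_b$ and any $F_1$, and let $F^B$ be the solution of Theorem \ref{thm3}. We apply Lemma \ref{lem:comp} on the intervals $[0,m]$, $m\in\mathbb N$, with a diagonal argument. Any sequence $B\to\infty$ then has a subsequence along which $F^B$ converges to a solution $F$ of \eqref{eq:weak} on $[0,\infty)$, with incoming data $F_b$ and $J=0$.

The limit satisfies \eqref{eq:e2} on the half-line, and $\int_0^\infty D(F)\,dy\le C$. The fluxes converge locally uniformly. By \eqref{eq:e4}, the quantities $p,U,\Theta$ of $F$ are therefore constant. They are the limits of the values for $F^B$ at $y=0$, and $p,\Theta\ge c$. Lemma \ref{lem:stab} gives, for almost every $y$,
\begin{equation}\label{eq:close}
 \rho^{-1}\big\|\sqrt F-\sqrt{M_\infty}\big\|_{L^2}^2+\big|\rho^{-1}-\Theta/p\big|^2\le CD(F).
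\end{equation}

Set $x(y)=\int_0^y\rho^{-1}$. Since $0<\rho^{-1}\le C$ almost everywhere, this map and its inverse are locally absolutely continuous. By \eqref{eq:close}, $x(y)\to\infty$ as $y\to\infty$. In the variable $x$, \eqref{eq:weak} becomes the identity of Definition \ref{def}. The integrability conditions hold because $\av{|v|^kF}\,dx=\av{|v|^kf}\,dy\le p^{-1}\Pi[W^k]\,dy$ by \eqref{eq:pair}, and $\rho\,\Pi\,dx=\Pi\,dy$.
\end{proof}

\subsection{Convergence at infinity}
\begin{proof}[Proof of Theorem \ref{thm1}, convergence]
Integrating \eqref{eq:close} in $y$ gives \eqref{eq:conv1}. In particular $\int_x^{x+1}\rho\le C$, so unit intervals in $x$ correspond to intervals of bounded length in $y$. Hence $\int_x^{x+1}\av{|v|^{2k}F}\le C_k$. The first limit in \eqref{eq:conv2} follows from \eqref{eq:conv1} and the Cauchy--Schwarz inequality.

At points where $D(F)\le1$, Lemma \ref{lem:tight} gives $\rho\le C$. At these points, by \eqref{eq:close} and \eqref{eq:e2},
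\[
 |\av{v_1\phi(F-M_\infty)}|^2\le2\big\|\sqrt F-\sqrt{M_\infty}\big\|_{L^2}^2\av{v_1^2\phi^2(F+M_\infty)}\le C_\phi D(F).
\]
By \eqref{eq:Abd}, \eqref{eq:e2} and \eqref{eq:equi}, the flux $\av{v_1\phi F}$ is uniformly continuous in $y\in[0,\infty)$. Since $D(F)$ is integrable, the second limit follows.
\end{proof}

\section{The hydrodynamic limit}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $F=F^B$ be the solution of Theorem \ref{thm3} with $B=1/\eps$. Define
\[
 a_\eps=\eps\int_0^B\frac{dy}\rho,\qquad x(y)=\frac\eps{a_\eps}\int_0^y\frac{dy'}\rho,\qquad F^\eps(x(y),v)=a_\eps F(y,v).
\]
As in Section \ref{sec3}, $F^\eps$ is a weak solution of the equation in \eqref{eq:slab}. Its mass is $\eps B=1$. The boundary condition at $x=0$ holds because $J=0$, and the one at $x=1$ by the definition of $j$.

\emph{Step 1: The upper bound.} Let $M(y)=M_{p/\Theta(y),U(y),\Theta(y)}$. By Lemma \ref{lem:stab} and \eqref{eq:e1},
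\begin{equation}\label{eq:h1}
 \int_0^1\big\|\sqrt{F^\eps}-\sqrt{a_\eps M}\big\|_{L^2}^2\,dx=\eps\int_0^B\big\|\sqrt F-\sqrt M\big\|_{L^2}^2\,\frac{dy}\rho\le C\eps .
\end{equation}
The same lemma and \eqref{eq:e4} give
\[
 \eps\int_0^{Bz}\frac{dy}\rho=\frac1p\int_0^z\bar T+O(\sqrt\eps),\qquad 0\le z\le1 .
\]
The solution \eqref{eq:parab} of \eqref{eq:NSF} has pressure $\bar p=\int_0^1\bar T$, and the point with mass coordinate $z$ is $\bar x(z)=\bar p^{-1}\int_0^z\bar T$. Therefore $a_\eps p=\bar p+O(\sqrt\eps)$ and $x(Bz)=\bar x(z)+O(\sqrt\eps)$. By \eqref{eq:e4}, the parameters of $a_\eps M$ and $M^\eps$ differ by $O(\sqrt\eps)$ at every $x$. They lie in a fixed compact set, on which $(\rho,u,T)\mapsto\sqrt{M_{\rho,u,T}}\in L^2$ is Lipschitz. So \eqref{eq:rate} follows from \eqref{eq:h1}.

\emph{Step 2: The boundary values.} They stay in a compact set by Theorem \ref{thm3}. Section \ref{sec3} shows that every sequence $\eps\to0$ has a subsequence along which $(u^0_\eps,T^0_\eps)$ converges to an end state of $F_0$. For the other wall, replace $(y,v_1)$ by $(B-y,-v_1)$ and use $c\le j\le C$.

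\emph{Step 3: The lower bound.} Suppose that the left side of \eqref{eq:rate} is $o(\eps)$ along a sequence. Then
\[
 \int_0^B\big\|\sqrt F-\sqrt{M^\eps/a_\eps}\big\|_{L^2}^2\,\frac{dy}\rho\to0 .
\]
Extract a subsequence as in Section \ref{sec3}. On bounded intervals of $y$, the density $\rho$ converges in measure and $M^\eps/a_\eps\to M_\infty$. Hence the limit of $F^B$ is identically $M_\infty$. Its incoming trace is $F_0$, so $F_0=M_\infty$ on $\{v_1>0\}$. The same argument applies to $F_1$.
\end{proof}

\appendix

\section{Entropy dissipation}\label{appA}

Let $\mathcal K_\Lambda$ be the set of $0\le F\in L^1(\R^3)$ such that
\begin{equation}\label{eq:KL}
 \av{v_1^2(1+|v|^{14})F}\le\Lambda,\qquad \min_{w_1=0}\av{v_1^2|v-w|^2F}\ge\Lambda^{-1}.
\end{equation}
In this appendix constants depend only on $\Lambda$, and triple integrals are taken with respect to $dv\,dv_*\,d\sigma/4\pi$. For $N>1$ and $s,t\ge0$ we have $s\le Nt+(s-t)\log(s/t)/\log N$. Hence, for any function $q(v,v_*,\sigma)$ with values in $[0,1]$,
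\begin{equation}\label{eq:AN}
 \frac1\rho\iiint qFF_*\le\frac N\rho\iiint qF'F_*'+\frac{D(F)}{\log N}.
\end{equation}

We use three classical facts \cite{BM,CIP,V}.
\begin{itemize}
\item[(i)] If $0\le F\in L^1$, $F\neq0$ and $F'F_*'=FF_*$ almost everywhere, then $F$ is a Maxwellian.
\item[(ii)] For a finite measure $\mu$, let $\Gamma\mu$ be the image of $\mu\otimes\mu\otimes d\sigma/4\pi$ under the map $(v,v_*,\sigma)\mapsto v'$. Bobylev's identity states that $\widehat{\Gamma\mu}(\xi)=\int\hat\mu(\xi^+)\hat\mu(\xi^-)\,d\sigma/4\pi$, where $\xi^\pm=(\xi\pm|\xi|\sigma)/2$.
\item[(iii)] Let $M$ be a Maxwellian and $P$ the orthogonal projection of $L^2(\R^3)$ onto $\sqrt M\operatorname{span}\{1,v,|v|^2\}$. For $h=\sqrt M\phi\in L^2$, and with a universal constant $c>0$,
\[
 \iiint MM_*(\phi'+\phi_*'-\phi-\phi_*)^2\ge c\av M\,\|h-Ph\|_{L^2}^2 .
\]
\end{itemize}

\begin{lemma}\label{lem:tight}
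Every $F\in\mathcal K_\Lambda$ has $\rho\ge c$. The set of $F\in\mathcal K_\Lambda$ with $D(F)\le\Lambda$ is tight, and $\rho\le C$ on it. Suppose that a sequence $F_n$ in this set converges narrowly to a measure $F$, and that $\av{v_1F_n}\to0$. Then $F\in L^1$ and $D(F)\le\liminf D(F_n)$. If moreover $D(F_n)\to0$, then $F$ is a Maxwellian and $F_n\to F$ in $L^1$.
\end{lemma}

\begin{proof}
\emph{Step 1: Mass and tightness.} By \eqref{eq:KL} with $w=0$, $F$ has mass at least $c$ in a fixed ball $\{|v|\le R_1\}$. We claim that there are $R,\eta>0$ such that
\[
 \int_{|v|\le R,\ |v-w|\ge9\eta}F\,dv\ge c\qquad\text{whenever }w_1=0 .
\]
This is clear if $|w|\ge R_1+1$. Otherwise, for small $\eta$ and large $R$, the sets $\{|v-w|<9\eta\}$ and $\{|v|>R\}$ contribute less than $1/(2\Lambda)$ to $\av{v_1^2|v-w|^2F}$, and the claim follows.

For uniformly distributed $\sigma$, each of $v_1'$ and $v_{*1}'$ is uniformly distributed on an interval of length $|g|$. If $\rho\ge2\Lambda/\eta^2$, at least half of the mass lies in $\{|v_1|\le\eta\}$. If $|g|\ge8\eta$, the event $\{|v_1'|,|v'_{*1}|\ge\eta\}$ has probability at least $\frac12$. Taking its indicator for $q$ in \eqref{eq:AN}, and using the claim, we obtain
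\[
 c\le\frac{N\Lambda^2}{\eta^4\rho}+\frac\Lambda{\log N}.
\]
With $N$ large, this bounds $\rho$. Next take $q=\mathbf 1_{\{|v_1'|\ge r/8\}}$ with $r\ge2R$, and keep only $|v|\ge r$ and $|v_*|\le R$ on the left of \eqref{eq:AN}. We get $c\int_{|v|\ge r}F\le64N\Lambda r^{-2}+\Lambda/\log N$, which proves tightness.

\emph{Step 2: Absolute continuity.} The limit $F$ has $\av{v_1F}=0$ and satisfies \eqref{eq:KL}, so it is not a Dirac mass. Let $f=F/\rho$, and let $m=f\otimes f\otimes d\sigma/4\pi$ on $\{g\ne0\}$. Let $m'$ be its image under the homeomorphism $(v,v_*,\sigma)\mapsto(v',v_*',g/|g|)$. The function $(s-t)\log(s/t)$ is nonnegative, convex and homogeneous of degree one. The corresponding functional of $(m,m')$, which equals $D/\rho$ for densities, is therefore lower semicontinuous under vague convergence. Being finite, it forces $m\ll m'$.

For any point $w$, the set $\{v=w\}$ is $m'$-null, while its $m$-measure is $f(\{w\})(1-f(\{w\}))$. So $f$ has no atoms. Taking marginals gives $f\ll\Gamma f$, and hence $f\ll\Gamma\Gamma f$.

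Let $\Gamma_\delta f$ be the part of $\Gamma f$ which comes from pairs with $|g|\ge\delta$. It is a mixture of uniform measures on spheres of radius at least $\delta/2$, so its Fourier transform is bounded by $2/(\delta|\xi|)$. If $\theta$ is the angle between $\xi$ and $\sigma$, then $|\xi^+||\xi^-|=\frac12|\xi|^2\sin\theta$. By (ii),
\begin{equation}\label{eq:four}
 |\widehat{\Gamma\Gamma_\delta f}(\xi)|\le\min\big(1,C(\delta|\xi|)^{-2}\big).
\end{equation}
Thus $\Gamma\Gamma_\delta f\in L^2$. These measures increase to $\Gamma\Gamma f$ as $\delta\downarrow0$, so $f$ is absolutely continuous.

\emph{Step 3: Strong convergence.} If $D(F_n)\to0$, then $F$ is a Maxwellian by (i). Moreover $\|f_n-\Gamma f_n\|_{L^1}\le CD(F_n)^{1/2}\to0$. Since $f$ has no atoms, $\limsup_n\|\Gamma f_n-\Gamma_\delta f_n\|_{L^1}\to0$ as $\delta\to0$. The map $\Gamma$ is $2$-Lipschitz on subprobability measures, so $\limsup_n\|f_n-\Gamma\Gamma_\delta f_n\|_{L^1}\to0$ as well. By \eqref{eq:four}, $\Gamma\Gamma_\delta f_n$ is bounded in $H^{1/4}$ for each $\delta$. Together with tightness, this makes $(f_n)$ precompact in $L^1$.
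\end{proof}

\begin{lemma}\label{lem:stab}
Let $F\in\mathcal K_\Lambda$ with $\av{v_1F}=0$, and let $M=M_{p/\Theta,U,\Theta}$ be defined by \eqref{eq:pUK}. Then
\[
 \rho^{-1}\big\|\sqrt F-\sqrt M\big\|_{L^2}^2+\big|\rho^{-1}-\Theta/p\big|^2\le CD(F),\qquad
 |u-U|^2\le CD(F)\av{(1+|v|^2)f}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:KL}, the parameters of $M$ lie in a compact set. The functions $F$ and $M$ have the same moments against the five polynomials
\[
 q\in\{v_1,\ v_1^2,\ v_1^2v_2,\ v_1^2v_3,\ v_1^2|v|^2\}.
\]
Let $h=\sqrt F-\sqrt M$, and write $\|\cdot\|$ for the $L^2$ norm. We prove that $\|h\|^2\le C\rho D(F)$. Since $\|h\|^2\le\rho+\av M\le C\rho$, we may assume that $D(F)$ is small. Then $\rho\le C$, and Lemma \ref{lem:tight} shows that $\|h\|$ is uniformly small. Indeed, along a sequence with $D\to0$, every limit point is a Maxwellian, and it is identified by the five moments.

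With $h=\sqrt M\phi$ we have $\sqrt{FF_*}=\sqrt{MM_*}(1+\phi+\phi_*)+hh_*$. The inequality $(s-t)\log(s/t)\ge4(\sqrt s-\sqrt t)^2$ and (iii) give
\[
 \|h-Ph\|\le C\big(D(F)^{1/2}+\|h\|^2\big).
\]
For each of the five polynomials, $2\av{q\sqrt Mh}=-\av{qh^2}$. By H\"older's inequality and \eqref{eq:KL},
\[
 |\av{qh^2}|\le\|h\|^{3/2}\av{q^4(F+M)}^{1/4}\le C\|h\|^{3/2}.
\]
The five numbers $\av{q\sqrt M\,Ph}$ determine $Ph$. To see this, note that a Maxwellian with density $\varrho$, velocity $(w_1,w_\perp)$ and temperature $T$ has the moments
\[
 \big(\varrho w_1,\ \varrho T,\ \varrho Tw_\perp,\ \varrho T(|w_\perp|^2+5T)\big)+O(w_1^2),
\]
and that the differential of this map is invertible at $w_1=0$. Consequently $\|h\|\le C(D(F)^{1/2}+\|h\|^{3/2})$, and the last term is absorbed.

The bound on $\rho^{-1}$ follows from $|\sqrt\rho-\av M^{1/2}|\le\|h\|$ and $\rho\ge c$. The bound on $u-U$ follows from $\|\sqrt f-\sqrt{M/\av M}\|\le2\|h\|/\sqrt\rho$ and the Cauchy--Schwarz inequality.
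\end{proof}

\section{Compactness of solutions}\label{appB}

\begin{lemma}\label{lem:comp}
Let $I$ be a compact interval, and let $b^{(n)},b^{(\infty)}\le b$ be kernels with $b^{(n)}\to b^{(\infty)}$ almost everywhere. Suppose that $F_n$ satisfies \eqref{eq:weak} on $I$ with kernel $b^{(n)}$, up to a remainder which tends to zero in $L^1(I)$ for each test function. Suppose that $\av{v_1F_n}\to0$ uniformly, that $F_n(y)\in\mathcal K_\Lambda$ for almost every $y$, and that for every $k$
\[
 \sup_I\av{v_1^2(1+|v|^k)F_n}+\int_I\big(\Pi_n[1+W^k]+D(F_n)\big)\,dy\le C_k .
\]
Then there is a solution $F$ of \eqref{eq:weak} with kernel $b^{(\infty)}$ such that, along a subsequence, $F_n(y)\to F(y)$ narrowly, in measure with respect to $y$. All fluxes $\av{v_1\phi F_n}$ converge uniformly, and the integrals of $D$ and $\Pi[1+W^k]$ over subintervals are lower semicontinuous.

If $\av{|v_1|(\HH(F_n)+|v|^kF_n)}$ is bounded at an endpoint for every $k$, then the traces there converge weakly in each $L^1(|v_1|(1+|v|^k)dv)$ to a trace of $F$.
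\end{lemma}

\begin{proof}
The mean of $(g_1')^2$ over $\sigma$ is $|g|^2/3$, and $\rho^{-1}\iint g_1^2FF_*\le2p$. Hence \eqref{eq:AN} with $q=(g_1')^2\mathbf 1_{\{W\le R\}}/(2R^2)$ gives
\begin{equation}\label{eq:equi}
 \Pi[\mathbf 1_{\{W\le R\}}]\le6Np+\frac{6R^2D(F)}{\log N}.
\end{equation}
Together with the moment bounds, this shows that $\Pi_n[1+W^k]$ is equi-integrable on $I$ for every $k$. By \eqref{eq:Abd}, the fluxes are equicontinuous.

If $\varphi\in C_c^2(\{v_1\ne0\})$, then $\av{\varphi F_n}$ is bounded and is the flux of $\varphi/v_1$. By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence $F_n(y)$ converges vaguely on $\{v_1\ne0\}$ to a measure $F(y)$, for almost every $y$.

Fix such a $y$ and any further subsequence on which $D(F_n(y))$ is bounded. By Lemma \ref{lem:tight}, it is narrowly precompact and its limit points are absolutely continuous. They do not charge $\{v_1=0\}$, so they all equal $F(y)$. The fluxes converge along this subsequence too, since $\rho_n$ and $\av{v_1^2\phi^2F_n}$ are bounded.

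By Fatou's lemma, $\liminf D(F_n(y))<\infty$ almost everywhere. Thus $F(y)\in\mathcal K_\Lambda$ and $D(F(y))\le\liminf D(F_n(y))$ almost everywhere. The sets $\{D(F_n)>N\}$ have measure at most $C/N$, so $F_n(y)\to F(y)$ narrowly in measure. The fluxes converge in measure, hence uniformly.

By \eqref{eq:Abd}, the functions $\A\phi$ for the kernels $b^{(n)}$ converge locally uniformly to the one for $b^{(\infty)}$. If we insert a continuous cutoff at $W\sim R$, the right side of \eqref{eq:weak} converges in measure, and hence in $L^1(I)$ by equi-integrability. The part removed is $O(1/R)$ in $L^1(I)$, by the moment bounds and Fatou's lemma. This proves \eqref{eq:weak} for $F$. The statement on traces follows from the Dunford--Pettis theorem and the uniform convergence of the fluxes.
\end{proof}

\end{document}
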